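# The outer bi-Lipschitz classification of definable surface germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to outer bi-Lipschitz equivalence, all closed germs of dimension at most two that are definable in a polynomially bounded o-minimal structure. The invariant is a finite decorated tree. It is complete, and we determine exactly which trees occur. It is also preserved by bi-Lipschitz maps that are not definable. In particular, bi-Lipschitz equivalent semialgebraic surface germs are semialgebraically bi-Lipschitz equivalent.

## 1. Introduction

Fix a polynomially bounded o-minimal structure on $\mathbb R$ with field of exponents $\mathbb F$. For semialgebraic or globally subanalytic sets, $\mathbb F=\mathbb Q$.

**Previous results.** Definable families contain finitely many Lipschitz types [M, V]. Birbrair [B] classified surface germs for the inner metric. For the outer metric, classifications are known for real curves [BF] and for complex plane curves (Pham–Teissier, [F], [NP]). The "pizza" of [BFGG] classifies Lipschitz functions on the plane up to contact equivalence.

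Birbrair and Gabrielov [BG1] studied *normal pairs*: unions of two normally embedded Hölder triangles whose boundary arcs satisfy certain tangency conditions. They proved that the $\sigma\tau$-pizza of such a pair is an invariant and conjectured that it is complete. In [BG2] they proved this conjecture and a realization theorem. Snakes and circular snakes have been classified up to a weaker equivalence [GS, CMS]. The outer classification of general surface germs is stated as open in [CMS, MSS], and I know of no later solution.

**New results.** In this paper a *germ* is a closed definable germ $(X,0)\subset(\mathbb R^n,0)$ of dimension at most $2$, with a definable colouring of $X\setminus\{0\}$ by finitely many colours. Using one colour gives the usual problem. An *equivalence* is a germ of colour-preserving homeomorphism $(X,0)\to(Y,0)$ that is bi-Lipschitz for the Euclidean distances. It need not be definable. Reduced cable trees are finite combinatorial objects, defined in §2.

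**Theorem.** *One can attach to every germ $X$ a reduced cable tree $D(X)$, well defined up to isomorphism, with the following properties.*

**(A)** *For germs $X$ and $Y$, the following are equivalent:*

1. *$X$ and $Y$ are equivalent;*
2. *$D(X)\cong D(Y)$;*
3. *there is a definable equivalence $X\to Y$ preserving the distance to the origin.*

**(B)** *Every reduced cable tree is $D(X)$ for an explicit germ $X$. This germ is semialgebraic if the data of the tree are rational.*

**Corollary 1.** *Cable trees classify all finite tuples $(T_1,\dots,T_m)$ of oriented Hölder triangles, up to outer bi-Lipschitz maps of the union that preserve each triangle and its orientation. No normal embedding or boundary condition is needed.*

The results of [BG1, BG2] concern normal pairs, a special case of $m=2$, and definable maps.

**Corollary 2.** *Outer bi-Lipschitz equivalent semialgebraic surface germs are semialgebraically outer bi-Lipschitz equivalent. Every subanalytic surface germ is subanalytically outer bi-Lipschitz equivalent to a semialgebraic one.*

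**Corollary 3.** *Outer bi-Lipschitz equivalence of semialgebraic surface germs defined over the real algebraic numbers is decidable.*

**Borrowed ideas.** As in [BG1], we work with the ultrametric space of arcs. The use of valued fields and trees of non-trivial balls is inspired by [H, HY, BH]. Lemma 4.2 is a form of the arc criterion of [F, BG2]. The last step of §7 is the conjugacy criterion for tree automorphisms [GNS], which we reprove. Besides basic o-minimality and transfer for ultrapowers, the only result used without proof is the preparation theorem stated in §3.

## 2. Cable trees

A *contact function* on a set is a symmetric function $c$ that equals $\infty$ exactly on the diagonal and satisfies $c(s,s'')\ge\min(c(s,s'),c(s',s''))$.

**Definition 2.1.** A *cable tree* consists of the following data.

1. A finite rooted tree whose vertices have heights in $\mathbb F\cup\{\infty\}$. The root has height $1$, and heights increase strictly away from it. A *leaf* is a non-root vertex with only one edge.

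2. For each edge $e$, with end heights $a<b$, a finite set $S_e$ of *strands*, possibly empty. For distinct $s,s'\in S_e$ there is an affine function $c_{ss'}(q)=\alpha q+\beta$ with $\alpha,\beta\in\mathbb F$. We put $c_{ss}=\infty$. For each $q\in(a,b)$, the numbers $c_{ss'}(q)$ must form a contact function with values $\ge q$.

3. For each vertex $w$ of finite height $q$, an involution $\iota=\iota_w$ of $S_w=\bigsqcup_{e\ni w}S_e$. Put $c_w(s,s')=c_{ss'}(q)$ for strands of the same edge, and $c_w(s,s')=q$ otherwise. We require that $\iota$ preserve $c_w$ and that $c_w(s,\iota s)=q$ for all $s$.

4. For each such vertex $w$, a finite set $\Lambda_w$, possibly empty, with a contact function $c_w\ge q$ taking values in $\mathbb F\cup\{\infty\}$, and a permutation $\mu=\mu_w$. We require that $\mu$ preserve $c_w$ and that $c_w(s,\mu s)>q$ for all $s$.

5. A colour for each strand, each element of each $\Lambda_w$, and each leaf of infinite height. The maps $\iota$ and $\mu$ must preserve colours.

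Finally, we require $S_w\cup\Lambda_w\neq\emptyset$ at each leaf of finite height. Isomorphisms are bijections preserving all these data.

Put $c_w=q$ between $S_w$ and $\Lambda_w$. The classes of the relation $c_w>q$ are the *cables* at $w$. Thus $\iota$ sends each cable in $S_w$ to a different cable, while $\mu$ preserves each cable in $\Lambda_w$.

Two distinct affine functions agree at no more than one point. This gives:

**(2.1)** For three distinct strands of an edge, two of the three functions $c_{ss'}$ coincide, and the third is at least as large along the edge.

**Definition 2.2.** A non-root vertex $w$ is *removable* in either of two cases.

**(R1)** It has exactly two edges, $\Lambda_w=\emptyset$, the involution $\iota_w$ exchanges the two strand sets, and $c_{\iota s,\iota s'}=c_{ss'}$ as affine functions.

**(R2)** It is a leaf, and the strand set of its edge is a disjoint union $A\sqcup A'$ of non-empty sets such that:

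- $c_{ss'}$ is constant within each part, and $c_{ss'}(q)\equiv q$ between the parts;
- if $w$ has finite height, then $\Lambda_w=\emptyset$ and $\iota_wA=A'$;
- if $w$ has infinite height, then $|A|=|A'|=1$ and both strands have the colour of $w$.

A cable tree is *reduced* if it has no removable vertex.

Informally, the tree is a family of nested balls in the link $X\cap\{|x|=t\}$. The strands cross the annuli between these balls. At distance $t^q$ from the centre, two strands are about $t^{c_{ss'}(q)}$ apart. The involutions say how the strands are joined, and $(\Lambda_w,\mu_w)$ describes closed curves that live at a single scale.

**Examples** (not used in the proofs).

- For a reduced complex plane curve in generic coordinates, the tree is just the root. The set $\Lambda$ consists of the Puiseux roots, $c$ is the order of their differences, and $\mu$ is the monodromy.
- For a normally embedded $\beta$-Hölder triangle, the tree forks at height $\beta$ into two infinite edges with one strand each.
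- Consider $\{z=0\}\cup\{z=x^\beta y^\alpha\}$ over $0\le y\le x$, where $\alpha\ge1$ and $\alpha+\beta>1$. Two edges leave the root, each with two strands. One is infinite and has $c(q)=\alpha q+\beta$. The other has $c\equiv\alpha+\beta$, and it forks at height $\alpha+\beta$ into two infinite edges with one strand each.

## 3. The model of a cable tree

### Two valued fields

Let $K$ be the field of germs at $0^+$ of definable functions of $t$. It is an elementary extension of our structure, and its definable sets are the germs of definable families parametrized by $t$. Put $v(f)=q$ if $f=ct^q+o(t^q)$ with $c\ne0$, and $v(0)=\infty$. For vectors put $v(x)=v(|x|)$. The *link*
$$L(X)=\{x\in K^n:\ x(t)\in X,\ |x(t)|=t\}$$
is closed, bounded and definable, of dimension at most $1$. On it, $v(x-y)$ is the tangency order of arcs. We call $v(x-y)$ the *contact* of $x$ and $y$.

We use two facts about $K$.

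**Boundedness.** A definable function whose values all have valuation $\ge0$ is bounded by a real constant. Otherwise half the supremum of its absolute value would still be an upper bound.

**Preparation** ([DS]; see also [N]). Let $f$ be a definable function on an interval of $K$. There is a finite subdivision such that, on each open subinterval, either $f=0$ or
$$v(f(u))=\beta+\alpha\,v(u-\theta)$$
for some $\alpha,\beta\in\mathbb F$ and $\theta\in K$.

The second field is a non-principal ultrapower ${}^*\mathbb R$, with the valuation $v$ whose ring consists of the finite elements. We normalize $v$ so that a chosen positive infinitesimal has valuation $1$.

Let $R$ be either field. Its value group $\Gamma$ is an ordered $\mathbb F$-vector space containing $\mathbb F$. By (2.1), the conditions in Definition 2.1(2) remain true for $q\in\Gamma$. When working over $R$, we let $t$ denote a positive element of valuation $1$. We set $t^\infty=0$. A map is *isometric* if it preserves valuations of differences.

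### The graph

Given a cable tree $D$ and $0<t<1$, build a coloured compact metric graph as follows.

- A strand $s$ of an edge with heights $a<b$ is a segment $\{s\}\times[t^b,t^a]$, with coordinate $u$.
- At a vertex $w$ of finite height $q$, the ends $u=t^q$ of $s$ and $\iota s$ are joined by a *connector* of length $2t^q$.
- Each $s\in\Lambda_w$ is an oriented segment of length $4t^q$, whose end is glued to the beginning of $\mu s$. So each orbit of $\mu$ gives a circle.
- Each infinite leaf is a point, called a *node*, to which the ends $u=0$ of its strands are glued.

Identify these graphs, for all $t$, with one graph $G$ by maps that are affine on each segment. Let $G_R$ be its set of $R$-points.

Let $\mathcal T$ be the tree of $D$, where an edge has one interior point for each height $q\in\Gamma$ with $a<q<b$. The root is the least element of $\mathcal T$, and $\wedge$ denotes the meet. Define $r:G_R\to\mathcal T$ by sending $(s,u)$ to the point of height $v(u)$ on its edge, and sending connectors, circles and nodes to their vertices. We say that $x$ lies *over* $r(x)$. Put $\delta(x)=\operatorname{ht}r(x)$.

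Let $p\in\mathcal T$ have finite height $q$. The fibre over $p$ is covered by *lanes* $\gamma_s:J_s\to r^{-1}(p)$, parametrized by arclength.

- If $p$ is interior to an edge $e$ and $s\in S_e$, put $\gamma_s(u)=(s,u)$ for $u>0$ with $v(u)=q$. Put $c_p(s,s')=c_{ss'}(q)$, and define cables at $p$ by $c_p>q$.
- If $p=w$ and $s\in S_w$, then $\gamma_s$ runs through the parts over $w$ of $\iota s$, the connector, and $s$, in that order. The point $\gamma_s(0)$ is the midpoint of the connector. Thus $\gamma_{\iota s}(z)=\gamma_s(-z)$.
- If $p=w$ and $s\in\Lambda_w$, then $J_s=\{v(z)\ge q\}$, and $\gamma_s$ winds around the circle from the beginning of $s$. Thus $\gamma_s(z+4t^q)=\gamma_{\mu s}(z)$.

Each $J_s$ is convex, is a union of open balls of radius $q$, and depends only on the cable of $s$.

Define $\langle x,x\rangle=\infty$, and put $\langle x,y\rangle=\operatorname{ht}(r(x)\wedge r(y))$ if $r(x)\ne r(y)$. For $x,y$ over the same point $p$ of finite height, put
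$$\langle x,y\rangle=\max\big\{\min(v(z-z'),c_p(s,s')):\ x=\gamma_s(z),\ y=\gamma_{s'}(z')\big\}.$$
Let $B(x)=\{y:\langle x,y\rangle>\delta(x)\}$, with $B(x)=\{x\}$ for a node.

**Lemma 3.1.** *Let $x=\gamma_s(z_0)$ lie over $p$, of finite height $q$, and let $A$ be the cable of $s$. The lanes give a bijection $A\times\{z:v(z-z_0)>q\}\to B(x)$. On this set,*
$$\langle\gamma_{s'}(z'),\gamma_{s''}(z'')\rangle=\min(v(z'-z''),c_p(s',s'')).\tag{3.1}$$
*For $y\notin B(x)$ we have $\langle x,y\rangle=\operatorname{ht}(r(x)\wedge r(y))$.*

*Proof.* The right side of (3.1) is a contact function on pairs $(s,z)$, with values $\ge q$. Over an interior point of an edge, each point is represented by only one pair. Over a vertex, the pairs representing a point form an orbit of $(s,z)\mapsto(\iota s,-z)$ or of $(s,z)\mapsto(\mu s,z-4t^q)$. These maps preserve the contact function, and distinct pairs in one orbit have contact exactly $q$. The assertions follow. ∎

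Consequently $\langle\,,\rangle$ is unchanged by a piecewise affine reparametrization that has slopes of valuation $0$, commutes with $r$, and is the same on all lanes of each cable. In particular, $r$ and $\langle\,,\rangle$ do not depend on the choice of $t$ with $v(t)=1$.

**Definition 3.2.** A *presentation* of $X$ by $D$ is a definable colour-preserving bijection $\varphi:G_K\to L(X)$ such that $v(\varphi x-\varphi y)=\langle x,y\rangle$ for all $x,y$.

## 4. Realization and completeness

**Proposition 4.1.** *For every cable tree $D$ there is a continuous definable map $\Psi:G\times(0,t_0)\to\mathbb R^\nu$ such that, over both fields,*
$$v(\Psi(x,t)-\Psi(y,t))=\langle x,y\rangle.$$
*Moreover, $D$ presents an explicit germ $X_D$, which is semialgebraic if the data of $D$ are rational.*

*Proof.* Call a function $f$ on $G_R$ *tame* if $v(f(x)-f(y))\ge\langle x,y\rangle$ for all $x,y$. Say that $f$ *separates* $x,y$ if $v(f(x)-f(y))\le\langle x,y\rangle$. We construct finitely many tame functions that separate all pairs. They will be the coordinates of $\Psi$.

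*(i) Edge functions.* Let $e$ have heights $a<b$. Let $f_e=u$ on its strands. On the rest of $G$, let $f_e=t^b$ on the upper side of $e$ and $f_e=t^a$ on the lower side. Then $v(f_e(x))$ is the height of the point of the closed edge nearest to $r(x)$.

If the path from $r(x)$ to $r(y)$ misses the closed edge, then $f_e(x)=f_e(y)$. Otherwise that path contains both nearest points. This proves the tameness inequality for $y\notin B(x)$. On $B(x)$, the function $f_e$ is the same $1$-Lipschitz function of $z$ on all lanes. So $f_e$ is tame.

*(ii) Strand functions.* If $c_{ss'}(q)=\alpha q+\beta$, put $m_{ss'}(u)=t^\beta u^\alpha$. Put $m_{ss}=0$. Then $m_{ss'}(u)\le u$ on $[t^b,t^a]$. Set
$$\chi_e(u)=\min\big(1,\ 4(u/t^b-1),\ 4(1-u/t^a)\big),$$
omitting the middle term if $b=\infty$. For $s_0\in S_e$, define $k_{s_0}(s,u)=\chi_e(u)m_{s_0s}(u)$ on the strands of $e$, and extend by zero.

*(iii) Vertex functions.* Fix a piecewise linear function $\eta:\mathbb R\to[0,1]$ with rational coefficients, equal to $1$ on $[-\frac54,\frac54]$ and to $0$ outside $[-\frac32,\frac32]$. Let $A$ be a cable at a vertex $w$ of finite height $q$. A *window* is a set
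$$\{\gamma_s(z_0+z):\ s\in A,\ |z|\le\tfrac32t^q\},$$
where $z_0=0$ if $A\subset S_w$, and $z_0\in\{0,2t^q\}$ if $A\subset\Lambda_w$. Its points have unique coordinates $(s,z)$. Its *core* is the part where $|z|\le\frac54t^q$. On each window define
$$g=t^q\eta(z/t^q),\qquad \tilde g=z\,\eta(z/t^q),\qquad g_{s_0}=t^{c_w(s_0,s)}\eta(z/t^q)\quad(s_0\in A),$$
and extend these functions by zero.

Every function $f$ in (ii) or (iii) satisfies $v(f(x))\ge\delta(x)$. So tameness need only be checked on each $B(x)$. Along a lane, $f$ is Lipschitz with a real constant; in (ii) this follows from $|\chi_e'|\le5/u$ and $m_{ss'}\le u$. Between two lanes at the same parameter, use
$$v(m_{s_0s}(u)-m_{s_0s'}(u))\ge c_{ss'}(v(u)),\qquad v(t^{c_w(s_0,s)}-t^{c_w(s_0,s')})\ge c_w(s,s').$$
The first inequality follows from (2.1), and the second from the ultrametric inequality. By (3.1), $f$ is tame.

*Separation.* There are three cases.

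- Suppose $r(x)\neq r(y)$, say $r(y)>p=r(x)\wedge r(y)$. Let $e$ be the edge leading from $p$ towards $r(y)$. Then $v(f_e(x))=\operatorname{ht}p<v(f_e(y))$, so $f_e$ separates.

- Suppose $r(x)=r(y)$ has height $q$, and $x=(s,z)$ lies in the core of a window. Then $g$ separates unless $y=(s',z')$ lies in that window with $\eta(z'/t^q)$ infinitely close to $1$. In that event, the identity $z=t^q\tilde g/g$ shows that $g$ or $\tilde g$ has an increment of valuation at most $v(z-z')$. The increment of $g_s$ has valuation $c_w(s,s')$. So one of these three functions separates.

- Suppose $r(x)=r(y)$ has finite height $q$, and neither point is in a core. Then both lie on strands, at points where $\chi=1$. If they are $(s,u)$ and $(s',u')$ on the same edge $e$, then $f_e$ or $k_s$ separates. If they lie on different edges, one of these edges, $e$, goes upward from $r(x)$. Then $f_e\le\frac34t^q$ at one point and $f_e=t^q$ at the other, so $f_e$ separates.

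This gives $\Psi$. Its coordinates are bounded by $2t$, so $\Psi_0=\Psi/(4\nu)$ satisfies $|\Psi_0|\le t/2$. Let $X_D$ be the union of $\{0\}$ and the image of
$$\big(\sqrt{t^2-|\Psi_0|^2},\ \Psi_0\big),$$
with colours taken from $G$. This map has norm $t$. For fixed $t$, its first coordinate is a $1$-Lipschitz function of the others. Hence it is a presentation of $X_D$. ∎

**Lemma 4.2.** *Let $f$ be a definable map on a definable set-germ at $0$. Suppose $|f(x)|\le C|x|$, and $|f(x)-f(y)|\le C|x-y|$ whenever $|x|=|y|$. Then $f$ is Lipschitz near $0$.*

*Proof.* Otherwise definable choice gives definable curves $x(\epsilon),y(\epsilon)\to0$ with $|f(x)-f(y)|>|x-y|/\epsilon$. Neither vanishes for small $\epsilon$. Let $\zeta$ be $y$ reparametrized by its norm, and put $y'=\zeta(|x|)$.

The definable curves $\zeta(t)$ and $f(\zeta(t))$ are $O(t)$, so their derivatives are bounded near $0$. Hence $|y-y'|$ and $|f(y)-f(y')|$ are $O(|x-y|)$. Also $|f(x)-f(y')|\le C|x-y'|=O(|x-y|)$. This is a contradiction. ∎

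**Proposition 4.3.** *Germs presented by isomorphic cable trees admit a definable equivalence preserving the norm.*

*Moreover, a presentation of $X$ is the germ of a definable homeomorphism $\Phi:G\times(0,t_0)\to X\cap\{0<|x|<t_0\}$ with $|\Phi(x,t)|=t$. Over ${}^*\mathbb R$, for $v(t)=v(t')=1$,*
$$v(\Phi(x,t)-\Phi(y,t'))=\min(\langle x,y\rangle,\ v(t-t')).\tag{4.1}$$

*Proof.* A presentation is the germ of a definable family of bijections $\Phi(\cdot,t):G\to X\cap\{|x|=t\}$. By Boundedness, for small $t$ the ratio
$$|\Phi(x,t)-\Phi(y,t)|\,/\,|\Psi(x,t)-\Psi(y,t)|\qquad(x\neq y)$$
lies between two positive real constants. Given presentations $\Phi,\Phi'$ by the same tree, apply Lemma 4.2 to $\Phi'\Phi^{-1}$ and to its inverse. This proves the first assertion.

The bounds on the ratio transfer to ${}^*\mathbb R$ and give (4.1) for $t=t'$.

On a segment of $G$ with affine parameter $\lambda\in[0,1]$, we have $\langle\lambda,\lambda'\rangle\ge1+v(\lambda-\lambda')$. By Boundedness, $|\Phi(\lambda,t)-\Phi(\lambda',t)|\le Ct|\lambda-\lambda'|$. Regard $(t,\lambda)$ as semialgebraic polar coordinates on a plane sector. Lemma 4.2 shows that $\Phi$ is Lipschitz on this sector. So $\Phi$ is continuous, and hence a homeomorphism because $G$ is compact. It also follows that
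$$|\Phi(y,t)-\Phi(y,t')|\le C'|t-t'|.$$
Together with $|\Phi(x,t)-\Phi(y,t')|\ge|t-t'|$, this gives (4.1). ∎

## 5. Every germ has a presentation

**Proposition 5.1.** *Every germ $X$ is presented by a cable tree.*

*Proof.* We work over $K$ with $L=L(X)$. If $L$ is empty, take the bare root. Assume $L\ne\emptyset$.

**Step 1: pieces.** By $C^1$ cell decomposition, $L$ is the union of a finite set and finitely many closed arcs $P_i$, called *pieces*, with these properties:

- two pieces meet only at common endpoints;
- the interior of each piece is $C^1$ and has one colour;
- $P_i$ is the graph of a $\frac1{100}$-Lipschitz map from an interval of a line to the orthogonal complement of that line.

Let $\ell_i$ be the orthogonal coordinate along this line. It is isometric on $P_i$. Convexity in $P_i$ refers to the order given by $\ell_i$. Every valuation ball meets $P_i$ in a convex set.

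Apply Preparation to each function $\operatorname{dist}(\cdot,P_j)$ on each $P_i$. Let $\Sigma\subset L$ consist of the isolated points, the endpoints of pieces, the subdivision points, and the points corresponding to those centres $\theta$ that lie in $\ell_i(P_i)$. Then:

$(*)$ If $\xi\subset P_i\setminus\Sigma$ is convex and all the functions $v(x-\sigma)$, $\sigma\in\Sigma$, are constant on $\xi$, then each $v(\operatorname{dist}(x,P_j))$ is constant on $\xi$.

A centre outside $\ell_i(P_i)$ causes no exception, because the distance to it is a positive constant plus the distance to an endpoint.

**Step 2: the tree.** Let $\mathcal T$ consist of the balls $\{x:v(x-\sigma)\ge q\}$, for $\sigma\in\Sigma$ and $1\le q\le\infty$. Order them by reverse inclusion, and let $q$ be the height. Let $Q\subset\mathbb F_{\geq1}$ be a finite set containing $1$ and all finite values $v(\sigma-\sigma')$ and $v(\operatorname{dist}(\sigma,P_i))$. The vertices are the balls with height in $Q\cup\{\infty\}$.

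For $x\in L$, let $\rho(x)$ be the smallest ball of $\mathcal T$ containing $x$. We say that $x$ lies over $\rho(x)$. The ultrametric inequality gives
$$v(x-y)=\operatorname{ht}(\rho(x)\wedge\rho(y))\quad\text{if }\rho(x)\ne\rho(y).\tag{5.1}$$

Let $p\in\mathcal T$ have finite height $q$. The fibre $\rho^{-1}(p)$ is $L\cap p$ minus the open balls of radius $q$ about the points of $\Sigma$. A *thread* over $p$ is a maximal convex subset of some $P_i\cap\rho^{-1}(p)$. Statement $(*)$ applies to threads. Call two threads over $p$ *parallel* if they meet a common open ball of radius $q$. If they are not parallel, all contacts between them equal $q$.

**Claim 1.** *Let $\xi\subset P_i$ and $\xi'\subset P_j$ be distinct parallel threads. Then $\ell_i$ is isometric on $P_j$, and $\ell_i(\xi)=\ell_i(\xi')$. There is a finite $c>q$ such that, for every $\ell_k$ that is isometric on $P_j$,*
$$v(x-x')=\min(v(\ell_kx-\ell_kx'),\,c)\qquad(x\in\xi,\ x'\in\xi').\tag{5.2}$$

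*Proof.* An open ball of radius $q$ meets at most one thread of each piece, so $i\ne j$. By $(*)$, the value $c=v(\operatorname{dist}(x,P_j))$ is constant on $\xi$, and $q<c<\infty$.

Let $x\in\xi$, and let $U$ be the open ball of radius $q$ about $x$. It contains no endpoint of a piece. So there is $x_1\in U\cap P_i$ with $q<v(x-x_1)<c$. Points of $P_j$ nearest to $x$ and $x_1$ span a chord whose direction is infinitely close to that of $x-x_1$. Thus the directions of the two base lines differ by less than $\frac1{10}$, and $\ell_i$ is monotone and isometric on $P_j$.

Since $U$ meets $P_j$ and misses its endpoints, there is a point $\pi(x)\in U\cap P_j$ with $\ell_i\pi(x)=\ell_ix$. The set $\pi(\xi)$ is convex, lies over $p$, and meets $\xi'$. Hence $\pi(\xi)\subset\xi'$. Reversing the roles of the threads, while keeping $\ell_i$, gives $\ell_i(\xi)=\ell_i(\xi')$.

The inequality $\le$ in (5.2) is clear. For the reverse inequality, take $y\in U\cap P_j\subset\xi'$ with $v(x-y)=c$, and use $v(y-x')=v(\ell_ky-\ell_kx')$. ∎

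So parallel threads meet the same open balls of radius $q$, and parallelism is an equivalence relation. We call $c$ the contact of the two threads, with $c=\infty$ if they coincide.

**Step 3: strands.** For each edge $e$, with heights $a<b$, choose $\sigma=\sigma_e\in\Sigma$ in its upper ball. By the choice of $Q$, there is a real $C\ge1$, common to all edges, such that each of the numbers $|\sigma-\sigma'|$ and $\operatorname{dist}(\sigma,P_i)$ is either at most $Ct^b$ or at least $t^a/C$. Put $N=1000C$ and $u(x)=|x-\sigma|$. Define the *shell*
$$Z_e=\{x\in K^n:\ Nt^b/2<u(x)<2t^a/N\}.$$

The shells are pairwise disjoint. Indeed, the shell of an edge above $e$ lies within $(C+1)t^b$ of $\sigma$. For incomparable edges, the distance between the centres exceeds the sum of the outer radii.

For $x\in Z_e$ we have $|x-\sigma'|\ge u(x)/2$ for all $\sigma'\in\Sigma$. So a point $x\in L\cap Z_e$ lies over the point of the closed edge with height $v(u(x))$.

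A piece meeting $Z_e$ contains a point $y$ within $Ct^b$ of $\sigma$. For $x\in Z_e$ on this piece, $x-\sigma$ is nearly parallel to the chord $x-y$, and hence to the tangent at $x$. Thus $\frac12\le|du/d\ell_i|\le2$ there. No endpoint of a piece lies in $Z_e$. Therefore $L\cap Z_e$ is a finite disjoint union of arcs, each mapped by $u$ isometrically onto $(Nt^b/2,\,2t^a/N)$.

Let $S_e$ be the set of these arcs, and let $\psi_s$ parametrize the arc $s$ by $u$. If $b=\infty$, put $\psi_s(0)=\sigma$. Set $I_e=[Nt^b,t^a/N]$. For finite $q\in[a,b]$, set $I_{e,q}=\{u\in I_e:v(u)=q\}$.

**Claim 2.** *Let $\xi$ be the thread containing $\psi_s(I_{e,q})$. For each thread $\xi'$ parallel to $\xi$, with contact $c$, there is $s'\in S_e$ with $\psi_{s'}(I_{e,q})\subset\xi'$ and*
$$v(\psi_s(u)-\psi_{s'}(u))=c\qquad(u\in I_{e,q}).$$
*For all strands $s'\in S_e$ not obtained in this way, this valuation equals $q$.*

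*Proof.* The open balls of radius $q$ about the points of $\psi_s(I_{e,q})$ lie in $Z_e$. By Claim 1, their union meets $\xi'$ in a convex set. This set therefore lies in one strand $s'$.

Given $u\in I_{e,q}$, choose $\psi_{s'}(u')\in\xi'$ having contact $c$ with $\psi_s(u)$. Since $|x-\sigma|$ is $1$-Lipschitz, $v(u-u')\ge c$. So $\psi_{s'}(u)$ lies in $\xi'$ and has contact at least $c$ with $\psi_s(u)$. By (5.2), the contact is exactly $c$.

Every point of $L$ in these balls lies on a thread parallel to $\xi$. This gives the last assertion. ∎

Hence $c_{ss'}(q):=v(\psi_s(u)-\psi_{s'}(u))$ depends only on $q=v(u)$, for $u\in I_e\setminus\{0\}$. For each $q$ it is a contact function with values $\ge q$.

For $s\ne s'$, apply Preparation to $|\psi_s-\psi_{s'}|$ on $I_e$. Consider a resulting subinterval $(u_1,u_2)$ with $v(u_2)<v(u_1)$. Each finite $q\in[v(u_2),v(u_1)]$ is the valuation of some $u\in(u_1,u_2)$ with $v(u-\theta)=\min(q,v(\theta))$: take a suitable real multiple of $t^q$. So
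$$c_{ss'}(q)=\beta+\alpha\min(q,v(\theta))$$
on this whole closed interval of heights. These closed intervals cover $[a,b]$. Thus $c_{ss'}$ is continuous and piecewise affine.

Over an interior point of $e$, the threads are exactly the sets $\psi_s(I_{e,q})$. So there $c_{ss'}(q)$ is the greatest contact between two threads, and it does not depend on $\sigma_e$ or $N$. Add all breakpoints to $Q$ and repeat the construction. We may then assume that every $c_{ss'}$ is affine.

**Step 4: vertices.** Remove all the arcs $\psi_s(I_e\setminus\{0\})$ from a piece. What remains is a finite union of points and intervals, called *gaps*, lying over vertices.

The closure of a gap lies over a single vertex. To see this, suppose that $x,y$ lie on one piece and that $\rho(y)>p=\rho(x)\wedge\rho(y)$. By (5.1), there is a point between them whose contact with $y$ is slightly larger than $\operatorname{ht}p$. That point lies over the interior of an edge.

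A gap over an infinite leaf is a point of $\Sigma$. Now let $w$ have finite height $q$. For $s\in S_w$, let $x_s$ be the end of $\psi_s(I_e)$ over $w$. A gap over $w$ contains no endpoint of its piece, so it is an open interval between two such ends. Each $x_s$ borders exactly one gap. Define $\iota s$ by requiring $x_{\iota s}$ to be the other end of this gap. The threads over $w$ are then the unions of a gap and its two adjacent sets $\psi_s(I_{e,q})$.

The gap bordering $x_s$ contains the continuation of the arc $s$ up to the boundary of its shell. So $v(x_s-x_{\iota s})=q$. Since the shells are disjoint, we also have $c_w(s,s')=v(x_s-x_{s'})$ for all $s,s'\in S_w$.

Suppose $c=c_w(s,s')>q$. By Claim 2, the threads of $x_s$ and $x_{s'}$ are parallel with contact $c$. Applying Claim 2 to $\iota s$ gives $s''\in\{s',\iota s'\}$ with $c_w(\iota s,s'')=c$. We cannot have $s''=s'$, because $c_w(s,\iota s)=q$. Hence $c_w(\iota s,\iota s')=c$. As $\iota$ is an involution, it preserves $c_w$.

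Take all $\Lambda_w$ empty and take colours from $L$. We have obtained a cable tree.

**Step 5: the presentation.** Send each node to its point of $\Sigma$. Put $\varphi(s,u)=\psi_s(\lambda_e(u))$, where $\lambda_e:[t^b,t^a]\to I_e$ is the increasing affine bijection. The map $\lambda_e$ is isometric and preserves $v(u)$.

For each class of parallel threads over a vertex, choose one member, lying in $P_i$ say, and put $\ell=\ell_i$. Map each corresponding connector onto its closed gap so that $\ell\circ\varphi$ is affine.

Then $\varphi:G_K\to L$ is a definable colour-preserving bijection, and $\rho\varphi=r$. By (5.1), it has the required property for points in different fibres. Each $\varphi\gamma_s$ is a monotone isometric parametrization of a thread. For points on non-parallel threads over $p$, both contacts equal $\operatorname{ht}p$.

By Claim 2, two parallel threads are the images of lanes $\gamma_s,\gamma_{s'}$ of one cable, and their contact is $c=c_p(s,s')$. We have
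$$v(\varphi\gamma_s(z)-\varphi\gamma_{s'}(z))\ge c\quad\text{for all }z.$$
On strands this is Claim 2. On connectors it follows from (5.2), because the affine functions $\ell\varphi\gamma_s$ and $\ell\varphi\gamma_{s'}$ agree to order $c$ at both ends. All contacts between the two threads are at most $c$. Therefore
$$v(\varphi\gamma_s(z)-\varphi\gamma_{s'}(z'))=\min(v(z-z'),c)=\langle\gamma_s(z),\gamma_{s'}(z')\rangle .$$
So $\varphi$ is a presentation. ∎

## 6. Reduction

**Proposition 6.1.** *Every germ is presented by a reduced cable tree.*

*Proof.* Let $w$ be removable in $D$. It suffices to construct a cable tree $D'$ with one vertex fewer, and a definable bijection $G_K\to G'_K$ preserving colours and $\langle\,,\rangle$.

*Case (R1).* Let the heights of the two edges be $a<q<b$. Merge the edges, identifying $s$ with $\iota_ws$. Parametrize each path "upper strand, connector, lower strand" by arclength $\tilde u\in[t^b,t^a+2t^q]$. Then $v(\tilde u)=\delta$. Map this interval affinely onto $[t^b,t^a]$. This reparametrization commutes with $r$, has slope of valuation $0$, and is the same for all strands. By Lemma 3.1, it preserves $\langle\,,\rangle$.

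*Case (R2).* Let the edge $e$ of $w$ have heights $a<b$ and lower vertex $w_0$, and write $\iota_0=\iota_{w_0}$. Let $j:A\to A'$ be $\iota_w$ if $b<\infty$, and the unique bijection otherwise.

For $s\in A$, let $\Pi_s$ be the path that goes up $s$, through the connector or node at $w$, and down $js$. Parametrize it by arclength $z$ from its midpoint. Then $|z|=u$ on the two strands, and $\delta=\min(v(z),b)$. The part of these paths strictly above $w_0$ is $A\times\{v(z)>a\}$. On this part,
$$\langle(s,z),(s',z')\rangle=\min(v(z-z'),c_{ss'}),\tag{6.1}$$
where $c_{ss'}=c_{js,js'}\ge b$ is constant. Indeed, if the heights differ, both sides equal the smaller height. If the heights equal $q<b$ and the signs of $z,z'$ differ, both sides equal $q$. In the remaining cases, (6.1) follows directly from the definition.

The sets $A$ and $A'$ are cables at $w_0$. Delete $w$ and $e$, and make one of the following changes.

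- If $\iota_0A\ne A'$, pair $\iota_0s$ with $\iota_0js$ for each $s\in A$. The new connector is $\Pi_s$ together with the two adjacent old connectors.
- If $\iota_0A=A'$, add $A$ to $\Lambda_{w_0}$ as a new cable, with $\mu=\iota_0j$. The new segment $s$ is $\Pi_s$ followed by the old connector from $js$ to $\mu s$.

The result is a cable tree $D'$. Rescale the new segments affinely to their standard length. The factor has valuation $0$ and is the same for all $s\in A$.

The new fibre over $w_0$ is the union of the old fibre and $A\times\{v(z)>a\}$. Its balls $B(x)$ are the old ones and this one additional set. On that set, (6.1) is formula (3.1). Contacts between that set and its complement are unchanged. By Lemma 3.1, $\langle\,,\rangle$ is preserved. ∎

## 7. Invariance

**Proposition 7.1.** *Let $X,Y$ be presented by reduced cable trees $D,D'$. If there is an equivalence $h:X\to Y$, not necessarily definable, then $D\cong D'$.*

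*Proof.* The case $X=\{0\}$ is trivial. Work over $R={}^*\mathbb R$, and put
$$M=\{x\in{}^*X:v(x)=1\},\qquad J=\{t>0:v(t)=1\}.$$
Proposition 4.3 identifies $M$ with $G_R\times J$, with contact given by (4.1). We regard $r$ and $\delta$ as functions on $M$. Define $M'$ likewise for $Y$.

The extension of $h$ is a colour-preserving isometric bijection $M\to M'$. It is the restriction of an internal homeomorphism.

Paths, loops and homotopies below are internal. *Connected* and *component* refer to such paths. Every path in a finite graph contains an arc with the same ends. By transfer, two points of a subset $E\subset G_R$ lie in the same component exactly when finitely many closed subsegments join them inside $E$. If $I\subset J$ is convex, the components of $E\times I$ are the products of the components of $E$ with $I$.

**Step 1: $h$ preserves $\delta$.** For $q\in\Gamma$ with $q\ge1$, put $U(x,q)=\{y\in M:v(x-y)>q\}$. Call such a ball $U$ *plain* if it has the following four properties.

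- **(P1)** Each point of $U$ has, in the internal sense, a neighbourhood in ${}^*X$ that has one colour and is homeomorphic to the plane.
- **(P2)** Every loop in $U$ is contractible in $M$.
- **(P3)** Each component of $U$ meets each smaller open ball in a connected or empty set.
- **(P4)** For any components $C,C'$ of $U$, the value $\max_{y\in C'}v(x-y)$ exists and is independent of $x\in C$.

The map $h$ preserves plainness. An open ball $U'$ inside a plain ball $U$ is plain. Indeed, by (P3) its components are the non-empty sets $C\cap U'$, and the maxima in (P4) between these are attained in $U'$.

If $\delta(x)<\infty$, then by Lemma 3.1 and (4.1), $U(x,\delta(x))$ is the product of a finite ultrametric space with two balls in $R$. It contains no node. Hence it is plain.

We show that $U(x,q)$ is not plain when $1\le q<\delta(x)$. Suppose it is plain. Choose a leaf $w\ge r(x)$, whose edge $e$ has heights $a<b$. The fibre over a leaf is non-empty, so we can choose $x'$ over $w$ with the same $t$-coordinate as $x$. Take $q'$ with $\max(a,q)<q'<b$.

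The ball $U'=U(x',q')$ lies in $U(x,q)$, so it is plain. Its $G_R$-factor consists of all points over $w$, and all points over $e$ at heights greater than $q'$.

If $b=\infty$, then (P1) forces exactly two strands, both of the colour of $w$. In this case let $\iota$ exchange them. If $b<\infty$, then (P2) forces $\Lambda_w=\emptyset$, since the circles of $G$ are not contractible in $M$. Hence $S_e\ne\emptyset$. In both cases the components of $U'$ correspond to the pairs $\{s,\iota s\}$.

Suppose $c_{s,\iota s}(\kappa)>\kappa$ for some $\kappa\in(q',b)$. Consider the open ball of radius $\kappa$ about a point of $s$ at height $\kappa$. It meets the component of $\{s,\iota s\}$ in a disconnected set, contrary to (P3). Hence $c_{s,\iota s}(\kappa)\equiv\kappa$. If $b=\infty$, this already gives (R2).

Let $b<\infty$ and $s'\notin\{s,\iota s\}$. The greatest contact of a point of $s$ at height $\kappa\in(q',b)$ with the component of $\{s',\iota s'\}$ is
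$$\max(c_{ss'}(\kappa),c_{s,\iota s'}(\kappa)).$$
By (P4), this is constant. The minimum of the same two numbers is $\kappa$, because $c_{s',\iota s'}(\kappa)=\kappa$. So one of the two affine functions is constant and the other is the identity.

Thus every $c_{ss'}$ is either constant or the identity. By the ultrametric inequality, constancy is an equivalence relation on $S_e$. Each class contains exactly one member of each pair $\{s',\iota s'\}$. So there are exactly two classes, exchanged by $\iota$. Again (R2) holds, which is impossible because $D$ is reduced.

Therefore $\delta(x)$ is the least $q\ge1$ for which $U(x,q)$ is plain, and it is $\infty$ if there is none. So $h$ preserves $\delta$.

**Step 2: the tree.** Fix a finite $q\ge1$. The sets $M_p=\{x:r(x)\ge p\}$, for $p\in\mathcal T$ of height $q$, are non-empty and partition $\{\delta\ge q\}$. They are the classes of the equivalence relation on $\{\delta\ge q\}$ generated by two relations:

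- $v(x-y)\ge q$;
- $x$ and $y$ are joined by a path in $\{\delta\ge q\}$.

Indeed, two points of $M_p$ have contact at least $q$ once we move one of them along $J$ to make their $t$-coordinates equal. If $p\ne p'$, then points of $M_p$ and $M_{p'}$ have contact less than $q$, and every path between them passes over $p\wedge p'$.

So $h$ maps the sets $M_p$ onto the corresponding sets for $Y$, preserving heights and inclusions. It induces an order- and height-preserving bijection $H:\mathcal T\to\mathcal T'$ with $Hr=r'h$. This includes the infinite leaves, each of which is determined by the points below it.

**Step 3: strands and involutions.** Mark in $\mathcal T$ the vertices of $D$ and the $H$-preimages of the vertices of $D'$. The marked points divide $\mathcal T$ into open intervals.

Over such an interval $I$, the components of $r^{-1}(I)$ correspond to the strands. The value $c_{ss'}(q)$ is the greatest contact between points of $s$ and $s'$ at height $q$. So $h$ matches the strands, their colours and their affine functions.

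Let $p$ be a marked point of finite height, and let $I(p)$ be the union of $p$ and the adjacent open intervals. The components of $r^{-1}(I(p))$ that lie entirely over $p$ correspond to the circles at $p$. Every other component contains exactly two strands over the adjacent intervals. This pairing is $\iota_p$ if $p$ is a vertex, and the obvious continuation otherwise. So $h$ matches the circles and these pairings.

Since $D$ is reduced, a marked point fails to be a vertex of $D$ exactly when it is not the root and these data satisfy (R1). The same holds for $D'$. Hence $H$ matches the vertices. We have now identified all the data except the triples $(\Lambda_w,c_w,\mu_w)$.

**Step 4: closed cables.** Let $w$ have finite height $q$. The circles at $w$ are the orbits of $\mu$ in $\Lambda_w$, and $h$ matches them, with their colours, to the circles at $H(w)$. For orbits $O,O'$ and $q<\kappa\le\infty$, put
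$$n(O,O',\kappa)=\#\{s'\in O':c_w(s,s')\ge\kappa\}\qquad(s\in O).$$
This does not depend on $s$.

Take $x$ on the circle of $O$. By Lemma 3.1, $n(O,O',\kappa)$ counts the components of $U(x,q)$ that lie on the circle of $O'$ and contain a point having contact at least $\kappa$ with $x$. So $h$ preserves these numbers.

Let $\kappa_1<\dots<\kappa_m=\infty$ list the values greater than $q$ taken by the contact functions on $\Lambda_w$ and $\Lambda'_{H(w)}$. Let $\mathcal P_k$ be the partition of $\Lambda_w$ defined by $c_w\ge\kappa_k$. Define $\mathcal P_k'$ similarly. The permutation $\mu$ acts on each $\mathcal P_k$, and it acts trivially on $\mathcal P_1$.

Two orbits $O,O'$ have the same image in $\mathcal P_k$ exactly when $n(O,O',\kappa_k)>0$. The image of $O$ has
$$n(O,O,\kappa_1)/n(O,O,\kappa_k)$$
elements. So the orbits in $\mathcal P_k$ and $\mathcal P_k'$ are matched, with equal sizes, compatibly with the projections $\mathcal P_{k+1}\to\mathcal P_k$.

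We construct compatible equivariant bijections $\mathcal P_k\to\mathcal P_k'$ inducing this matching. For $k=1$, take the matching itself. Given the bijection at level $k$, choose one block $E$ in each orbit of $\mathcal P_{k+1}$. In the matching orbit, choose a block $E'$ lying in the image of the parent of $E$. This is possible because an orbit projects onto its parent orbit. Send $\mu^iE$ to $(\mu')^iE'$. This is well defined because the two orbits have equal sizes.

At level $m$ we obtain a bijection $\Lambda_w\to\Lambda'_{H(w)}$ that preserves $\mu$, the colours and all the partitions. It therefore preserves $c_w$. Hence $D\cong D'$. ∎

## 8. Proofs of the main results

**Proof of the Theorem.** Let $D(X)$ be a reduced cable tree presenting $X$. It exists by Proposition 6.1. It is unique up to isomorphism by Proposition 7.1, applied to the identity map.

In (A), the implication $1\Rightarrow2$ is Proposition 7.1, the implication $2\Rightarrow3$ is Proposition 4.3, and $3\Rightarrow1$ is trivial. Part (B) is Proposition 4.1. ∎

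**Proof of Corollary 1.** Colour each non-zero point of $T_1\cup\dots\cup T_m$ by recording which triangles, and which of their initial boundary arcs, contain it. The colour-preserving equivalences are exactly the maps in the statement. ∎

**Proof of Corollary 2.** For the first assertion, apply (A) in the semialgebraic structure. For the second, work in the globally subanalytic structure. There $D(X)$ has rational data, so $X_{D(X)}$ is semialgebraic, and (A) applies. ∎

**Proof of Corollary 3.** Enumerate all pairs consisting of a reduced cable tree $D$ with rational data and a complexity bound. The existence of a semialgebraic equivalence $X\to X_D$ of that complexity is a first-order sentence over the real algebraic numbers. It is decidable by Tarski's theorem. By the Theorem, the search terminates, and the tree it finds is $D(X)$. Compute $D(Y)$ in the same way and compare the two finite objects. ∎
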